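\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1in]{geometry}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\airr}{\operatorname{a.\!irr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\defi}[1]{\textsf{#1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\theoremstyle{definition}
\newtheorem{irem}[ithm]{Remark}

\title{Low Degree Points on Modular Curves of Large Level}
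\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for every sufficiently large prime $p$, the least degree in which the modular curve $X(p)$ or $X_1(p^2)$ has infinitely many points is equal to its gonality. On these curves, and on $X_0(p)$ and $X_1(p)$, all but finitely many points of degree at most $1/54$ of the index are fibers of maps to $\pp^1$. The geometric input holds for every curve: an abelian variety of divisors whose pairwise sums span linear systems of bounded dimension is cut out on an auxiliary variety of bounded dimension and degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth, projective, geometrically integral curve over a number field $k$. Its \defi{arithmetic degree of irrationality} $\airr_k(C)$, also called its minimum density degree, is the least $e$ for which $C$ has infinitely many closed points of degree $e$. Its \defi{gonality} $\gon_k(C)$ is the least degree of a nonconstant map $C\to\pp^1_k$. Abramovich--Harris \cite{AH} and Frey \cite{Frey} deduced from Faltings' theorem that
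\begin{equation}\label{frey}
\gon_k(C)/2\le\airr_k(C)\le\gon_k(C).
\end{equation}
The two invariants can differ only if, for some $e<\gon_k(C)$, the locus $W_eC\subset\Pic^eC$ of effective classes contains a translate of a positive-dimensional abelian variety. Smith and Vogt \cite{SV} showed that every pair of values allowed by \eqref{frey} occurs, and that the invariants agree for sufficiently positive curves on a surface of irregularity zero. They also pointed to the modular curves as the case of arithmetic interest that geometric methods might reach.

For modular curves, the equality $\airr_k=\gon_k$ holds when the Jacobian has rank zero, and there are computations at individual levels and in small degrees; see for example \cite{DvH,DHJO}. At large level the Jacobian has many factors of positive rank and the gonality is not known. The general lower bounds in the literature come from halving the gonality bounds of Ogg \cite{Ogg} and Abramovich \cite{Abr}. Our main result is that equality holds in two infinite families.

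We write $X_\Gamma$ for the compact modular curve of a congruence subgroup $\Gamma$, and $\mu$ for the index of its image in $\mathrm{PSL}_2(\zz)$. The curves $X_0(N)$, $X_1(N)$ and $X(p)$ are given the models over $\qq$ whose functions are those with rational expansion at $\infty$.

\begin{ithm}\label{main}
Let $k$ be a number field. For every sufficiently large prime $p$, the curves $C=X(p)$ and $C=X_1(p^2)$ satisfy
\[\airr_K(C)=\gon_K(C)\]
for all number fields $K\subset k\cdot\qq^{\mathrm{ab}}$, such as $k$ and $k(\zeta_p)$. If $p\equiv1\pmod 4$ is sufficiently large, then the equality holds for every number field $K$.
\end{ithm}

These curves carry a function of degree less than $\mu/54$, so Theorem \ref{main} follows from a description of the points up to that degree. As in \cite{BELOV}, a closed point of $C_K$ is \defi{$\pp^1$-parameterized} if it is the fiber over a rational point of a morphism $C_K\to\pp^1_K$.

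\begin{ithm}\label{points}
Let $k$ be a number field, let $p$ be a sufficiently large prime, and let $C$ be one of $X_0(p)$, $X_1(p)$, $X(p)$, $X_1(p^2)$. For every number field $K\subset k\cdot\qq^{\mathrm{ab}}$, all but finitely many closed points of $C_K$ of degree at most $\mu/54$ are $\pp^1$-parameterized.

If $C$ is $X_0(p)$ or $X_1(p)$, or if $p\equiv1\pmod4$, then this holds for every number field $K$. In these cases $W_eC_\cc$ contains no positive-dimensional abelian translate for $e\le\mu/54$.
\end{ithm}

In particular, the gonality bounds of Ogg and Abramovich hold for $\airr$ itself at large prime level, without the factor of $2$ in \eqref{frey}.

\begin{icor}\label{x0x1}
For every sufficiently large prime $p$, we have $\airr_\qq X_0(p)\ge(p+1)/60$, and $\airr_KX_1(p)>(p^2-1)/202$ for every number field $K$.
\end{icor}

The method of \cite{SV} starts from an auxiliary surface. We go in the other direction and build an auxiliary variety out of the abelian translate. An \defi{abelian family} of degree $e$ on a complex curve $C$ is a pair $(L,A)$, with $L$ a line bundle of degree $e$ and $A\subset\Pic^0C$ a nonzero abelian subvariety, such that
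\begin{enumerate}
\item the set $U=\{\alpha\in A: h^0(L\otimes\alpha)=1\}$ is open and nonempty, and
\item the divisors $D_\alpha\in|L\otimes\alpha|$, for $\alpha\in U$, have no common point.
\end{enumerate}
Every positive-dimensional abelian translate in $W_eC$ gives an abelian family of degree at most $e$ after subtracting a fixed effective divisor. Let $s_\alpha$ be a section cutting out $D_\alpha$, and let $V_\gamma\subset H^0(L^2\otimes\gamma)$ be the span of the products $s_\alpha s_\beta$ with $\alpha+\beta=\gamma$. The \defi{doubling constant} of the family is $\max_\gamma\dim V_\gamma$.

\begin{ithm}\label{structure}
For every $r$ there is a constant $c(r)$ with the following property. Let $(L,A)$ be an abelian family with doubling constant $r$ on any curve $C$. Then there are a variety $Y\subset\pp^{r^2-1}$ of degree at most $c(r)$ and a morphism $\phi\colon C\to Y$, meeting the smooth locus, with $\phi^*\O(1)=L^3$, such that:
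\begin{enumerate}
\item every $D_\alpha$ is the pullback of an effective divisor on a resolution $\tilde Y$ of $Y$, and
\item $A$ lies in the image of $\Pic^0\tilde Y\to\Pic^0C$.
\end{enumerate}
\end{ithm}

The closest earlier result is that of Kadets and Vogt \cite{KV}. For points of minimal degree, they showed that $\dim|2D|=1$ and $\dim|2D|=2$ lead to covers of curves and to the curves of Debarre--Fahlaoui \cite{DF}. Theorem \ref{structure} is less precise but applies to every $r$. On modular curves its hypothesis is automatic.

\begin{ithm}\label{doubling}
There is an absolute constant $r_0$ such that every abelian family of degree at most $\mu/54$ on a modular curve $X_\Gamma$ of odd level has doubling constant at most $r_0$.
\end{ithm}

\begin{irem}
We do not prove that $\airr=\gon$ for $X_0(p)$ or $X_1(p)$. The best known upper bound for the gonality of $X_1(p)$ is about $11\mu/420$ \cite{DvH}, which is outside our range. For $p\equiv3\pmod4$, the restriction on $K$ is there because we cannot rule out families involving elliptic curves with complex multiplication by $\qq(\sqrt{-p})$.
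\end{irem}

Section 2 proves Theorems \ref{structure} and \ref{doubling}. For the latter, we twist $L$ by fractions of a natural polarization, of degree $\delta$ on $C$. The supersingular points in characteristic $2$ show that $\delta$ is large, and the spectral gap then bounds the doubling constant. Together the two theorems give a map from $X(p)$, of degree $O(\mu)$, to an abelian variety of bounded dimension. In Section 3 we exclude such maps, apart from the case of complex multiplication, by estimating the Faltings height of the target in two incompatible ways. Section 4 draws the arithmetic conclusions.

\section{Abelian Varieties in \texorpdfstring{$W_eC$}{We(C)}}

The base field in this section is $\cc$ unless stated otherwise. We write $\equiv$ for algebraic equivalence. The \defi{slope} of a vector bundle on a curve is its degree divided by its rank.

\subsection{Families with small doubling}

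Fix an abelian family $(L,A)$ of degree $e$ with doubling constant $r$. Let $\mathcal T$ be the irreducible variety of triples $(\alpha,\beta,\gamma)\in U^3$ with sum zero. Let $V\subset H^0(L^3)$ be the span of the sections $\ell(\alpha,\beta,\gamma)=s_\alpha s_\beta s_\gamma$ for such triples. The first step imitates Ruzsa's covering argument in additive combinatorics \cite{Ruz}.

\begin{lem}\label{cover}
The linear system $V$ is basepoint-free, and $\dim V\le r^2$.
\end{lem}
\begin{proof}
A general $D_\alpha$ misses any given point, which proves the first claim. Choose general $\tau_1,\dots,\tau_r\in U$. Linear independence is an open condition, so for general $\gamma$ the products $s_{\tau_i}s_{-\gamma-\tau_i}$ are a basis of $V_{-\gamma}$. For a general triple in $\mathcal T$ we therefore have
\[s_\alpha s_\beta s_\gamma\in\sum_i\cc\cdot s_{\tau_i}s_{-\gamma-\tau_i}s_\gamma\subset\sum_is_{\tau_i}V_{-\tau_i}.\]
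The right side is a fixed space of dimension at most $r^2$, and general triples span $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $\phi$ be the morphism to projective space given by $V$, and view each $\ell(\alpha,\beta,\gamma)$ as a linear form. Let $Y_0$ be the reduced intersection of all cubics containing $\phi(C)$, and let $Y_{j+1}$ be the reduced singular locus of $Y_j$. Take the largest $j$ with $\phi(C)\subset Y_j$, and let $Y$ be the unique component of $Y_j$ containing $\phi(C)$.

By B\'ezout's theorem, the degrees of the components of $Y_0$ have sum at most $3^{r^2}$. Reduced subschemes of bounded total degree form a bounded family, so their singular loci also have bounded total degree. As $j<r^2$, the degree of $Y$ is bounded in terms of $r$. Let $\tilde Y\to Y$ be a resolution that is an isomorphism over the smooth locus. Then $\phi$ lifts to $\tilde\phi\colon C\to\tilde Y$.

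Consider a $3\times3$ array of elements of $U$ whose rows $R_i$ and columns $C_i$ all have sum zero. The cubics $\prod\ell(R_i)$ and $\prod\ell(C_i)$ cut out the same divisor on $C$. They are therefore proportional on $C$, and hence on $Y$. So every prime divisor $P\subset\tilde Y$ satisfies
\begin{equation}\label{square}
\sum_i\operatorname{ord}_P\ell(R_i)=\sum_i\operatorname{ord}_P\ell(C_i).
\end{equation}

Fix $P$. The forms $\ell$ span $V$, so $\operatorname{ord}_P\ell$ vanishes at a general triple. For $\alpha\in U$, let $m_P(\alpha)$ be the value of $\operatorname{ord}_P\ell(\alpha,\beta,-\alpha-\beta)$ for general $\beta$. Apply \eqref{square} to an array whose first row is a given triple and whose second row is general. The third row is then also general, and we obtain
\[\operatorname{ord}_P\ell(\alpha,\beta,\gamma)=m_P(\alpha)+m_P(\beta)+m_P(\gamma)\qquad\text{for all }(\alpha,\beta,\gamma)\in\mathcal T.\]
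Hence $\mathcal D_\alpha=\sum_Pm_P(\alpha)P$ is a finite sum, and $\ell(\alpha,\beta,\gamma)$ has divisor $\mathcal D_\alpha+\mathcal D_\beta+\mathcal D_\gamma$ on $\tilde Y$. Pulling back to $C$ gives
\[\tilde\phi^*\mathcal D_\alpha+\tilde\phi^*\mathcal D_\beta+\tilde\phi^*\mathcal D_\gamma=D_\alpha+D_\beta+D_\gamma.\]
For fixed $\alpha$, the divisors $D_\beta+D_\gamma$ have no common point, so $\tilde\phi^*\mathcal D_\alpha\le D_\alpha$. The displayed identity then forces equality, which is (1).

Put $A'=\tilde\phi^*\Pic^0\tilde Y$. The group $\tilde\phi^*\Pic\tilde Y$ is a countable union of cosets of $A'$, and it contains $L\otimes\alpha$ for all $\alpha\in U$. Since $\cc$ is uncountable, $A\subset A'$.
\end{proof}

We say that a morphism from $C$ to an abelian variety $B$ is \defi{generating} if its image is not contained in a translate of a proper abelian subvariety.

\begin{cor}\label{albanese}
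There are a constant $c=c(r)$, a generating morphism $z\colon C\to B$ and an ample line bundle $\Theta$ on $B$ such that
\[1\le\dim B\le c\qquad\text{and}\qquad\deg z^*\Theta\le ce.\]
If $C$, $L$ and $A$ are defined over a number field $K$, then so is $B$.
\end{cor}
\begin{proof}
The varieties $Y$ lie in a bounded family. By Noetherian induction, they are fibers of finitely many families over affine bases, each with a simultaneous resolution $\varpi$, a relative Albanese morphism $\mathrm{alb}$, and a relatively ample line bundle $\Theta$ on the Albanese scheme. For $c'$ large, the sheaf $\varpi_*(\mathrm{alb}^*\Theta^{-1})\otimes\O(c')$ is globally generated on each family. So $\varpi^*\O(c')\otimes\mathrm{alb}^*\Theta^{-1}$ is generated by global sections over the smooth locus of $Y$. It follows that $\Theta$ has degree at most $3c'e$ on $C$. The dimension of $\Alb\tilde Y$ is also bounded.

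Let $B$ be the dual of $A'$. The map $C\to\Alb\tilde Y$ is the composite of a generating morphism $z\colon C\to B$ and a finite morphism, along which we pull back $\Theta$. The construction of $Y$ involves no choices, and $A'$ does not depend on the resolution. Thus $A'$ is stable under $\operatorname{Aut}(\cc/K)$.
\end{proof}

\subsection{Twisting by fractions of a polarization}

An \defi{isogeny bundle} on $C$ is a vector bundle of the form $M\otimes z^*\lambda_*M'$, where $z\colon C\to B$ is generating, $\lambda\colon B'\to B$ is an isogeny, and $M$, $M'$ are line bundles.

\begin{lem}\label{semistable}
Over any algebraically closed field, and for any morphism $z$, the bundle $M\otimes z^*\lambda_*M'$ and its pullbacks under finite maps of smooth curves are semistable.
\end{lem}
\begin{proof}
We have $B'\times_BB'\cong B'\times\ker\lambda$. Filtering $\O_{\ker\lambda}$ by ideals shows that $\lambda^*\lambda_*M'$ is an iterated extension of translates of $M'$. So on a finite cover of $C$ the bundle is an iterated extension of line bundles of equal degree.
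\end{proof}

Return to the family $(L,A)$, and put $a=\dim A$. Let $\mathcal P$ be the Poincar\'e bundle on $A\times\hat A$. Let $z\colon C\to\hat A$ be a generating morphism inducing the inclusion $A\subset\Pic^0C$, and let $\mathcal P_C$ be the pullback of $\mathcal P$ to $A\times C$. The direct image of $L\otimes\mathcal P_C$ on $A$ is reflexive of rank one. It is therefore a line bundle, which we write as $H^{-1}$. We obtain a section
\[s\in H^0\big(A\times C,(H\boxtimes L)\otimes\mathcal P_C\big)\]
that restricts to $s_\alpha$ on $\alpha\times C$ for $\alpha\in U$.

For a line bundle $M$ on $A$, let $\varphi_M\colon A\to\hat A$ be the map $u\mapsto t_u^*M\otimes M^{-1}$. For general $x\in C$ the line bundle $H\otimes z(x)$ is effective, so it is trivial on $(\ker\varphi_H)^0$. As $z$ is generating, this subgroup is zero, and hence $H$ is ample. Let $\hat H$ be the rational class on $\hat A$ with $\varphi_H^*\hat H\equiv H$, and set
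\[\delta=\deg z^*\hat H>0.\]

Fix $m\ge1$. Put $\lambda=m\varphi_H$ and $n=\deg\lambda$. Let $C_m=C\times_{\hat A}A$, with projections $\pi\colon C_m\to C$ and $y\colon C_m\to A$. Since $\lambda$ is self-dual,
\begin{equation}\label{decomp}
\pi_*\O_{C_m}=\bigoplus_{\kappa\in\ker\lambda}\kappa,
\end{equation}
where $\kappa\in A$ is viewed as a line bundle on $C$. In particular $C_m$ is connected. For $M\equiv H^{mj}$, consider the isogeny bundle
\[E_i(M)=\pi_*(\pi^*L^i\otimes y^*M)=L^i\otimes z^*\lambda_*M.\]
It has rank $n$. Since $\lambda^*\hat H\equiv H^{m^2}$, its slope is $ie+j\delta/m$.

The next lemma uses the convexity of the continuous rank function of Barja--Pardini--Stoppino \cite{BPS}, which is elementary for curves.

\begin{lem}\label{convex}
We have $\delta\le2e$. For $j\ge0$ and $M\equiv H^{mj}$,
\[h^0(E_1(M))\ge n\big(1+j-j(1-1/m)^a\big).\]
\end{lem}
\begin{proof}
Let $\psi(j)$ be the minimum of $h^0(E_1(M))/n$ over all $M\equiv H^{mj}$. It is attained for general $M$. By \eqref{decomp}, $\psi(0)\ge1$.

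To compute $\psi(-1)$, take a general $M\equiv H^m$ and put $\hat M=p_{\hat A*}(M\otimes\mathcal P)$. By \cite[Proposition 3.11]{Muk}, $\lambda^*\hat M$ is a sum of $h^0(M)$ copies of $M^{-1}$. Using \eqref{decomp}, and computing sections on $A\times C$ by both projections, we find
\[h^0(M)\,h^0(E_1(M^{-1}))=\sum_\kappa h^0(C,L\otimes\kappa\otimes z^*\hat M)=\sum_\kappa h^0(A,M\otimes t_\kappa^*H^{-1}).\]
Hence $\psi(-1)=(1-1/m)^a$. For $m=2$ this is positive, so the slope $e-\delta/2$ is nonnegative by Lemma \ref{semistable}.

Now take general $M\equiv H^{mj}$ and general $G_1,G_2\equiv H^m$. The bundles $G_1$ and $G_2$ have sections whose zero loci on $C_m$ are disjoint. So the sequence
\[0\to MG_1^{-1}\to M\oplus MG_2G_1^{-1}\to MG_2\to0\]
is exact after pulling back to $C_m$. Tensoring with $\pi^*L$ gives $2\psi(j)\le\psi(j-1)+\psi(j+1)$. Thus $\psi(j)\ge\psi(0)+j(\psi(0)-\psi(-1))$, which implies the lemma.
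\end{proof}

\begin{lem}\label{koszul}
If $m>a$, then there is a line bundle $M\equiv H^{m(a+1-2m)}$ with
\[nr\le\binom{2m-1}{a}h^0(E_2(M)).\]
\end{lem}
\begin{proof}
For $v\in A$, the product $\sigma_v(t,x)=s(t+v,x)s(t-v,x)$ is a section of $(H^2\boxtimes L^2)\otimes\mathcal P_C^2$, by the theorem of the square. Put $T=[m]^*H^2$. On $A\times C_m$ this line bundle becomes the pullback of $H^2\boxtimes(\pi^*L^2\otimes y^*T^{-1})$ under the automorphism $(t,x)\mapsto(t+my(x),x)$. Let $S=H^0(C_m,\pi^*L^2\otimes y^*T^{-1})$. By the K\"unneth formula,
\[\sigma_v(t,x)=\sum_i\theta_i(t+my(x))\,\xi_i(x)\qquad\text{with }\theta_i\in H^0(A,H^2),\ \xi_i\in S.\]
Specializing $t$ to a solution of $2t=\gamma$, we see that
\[\pi^*V_\gamma\subset S\cdot y^*H^0(A,T_\gamma),\qquad\text{where }T_\gamma=T\otimes\lambda(\gamma).\]
The right side depends only on $\gamma$ modulo $\ker\lambda$. By \eqref{decomp} the spaces $\pi^*V_{\gamma+\kappa}$ are linearly independent. For general $\gamma$ each has dimension $r$, so $nr\le\dim S\cdot y^*H^0(T_\gamma)$.

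Let $G=H^m$, and let $Z\subset H^0(G)$ be a basepoint-free subspace of dimension $a+1$. The Koszul complex shows that $Z\cdot H^0(M')=H^0(M'\otimes G)$ whenever $M'\otimes G^{-a}$ is ample. Since $T_\gamma\equiv G^{2m}$, it follows that
\[H^0(T_\gamma)=\Sym^{2m-a-1}Z\cdot H^0(M')\qquad\text{for some }M'\equiv G^{a+1}.\]
The symmetric power has dimension $\binom{2m-1}{a}$. Take $M=M'\otimes T^{-1}$.
\end{proof}

\subsection{Vector bundles on modular curves}

Put $\nu=\mu/12$. We need two bounds for the sections of a vector bundle on $X_\Gamma$. The first combines Ogg's use of supersingular points \cite{Ogg} with a Frobenius filtration in the spirit of St\"ohr--Voloch \cite{StV}.

\begin{prop}\label{char2}
Suppose that $\Gamma$ has odd level. An isogeny bundle $E$ on $X_\Gamma$ with $h^0(E)\ge3\rk E$ has slope at least $2\nu/7$.
\end{prop}
\begin{proof}
Pulling back multiplies the slope and $\nu$ by the same factor, so we may assume that the curve is $X(N)$ with $N\ge3$ odd. Choose a finitely generated field containing $\zeta_N$ over which the data defining $E$ are defined, and a discrete valuation on it of residue characteristic $2$. The curve has good reduction. So do $B$ and $B'$, which are isogenous to a quotient of its Jacobian. The maps $z$ and $\lambda$ and the line bundles extend to the smooth models. By semicontinuity and Lemma \ref{semistable}, we may now work on the geometric special fiber $X$, with a bundle $E$ of the same slope $\sigma$ and rank $\rho$ such that $h^0(E)\ge3\rho$ and all pullbacks of $E$ are semistable.

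The curve $E_0\colon y^2+y=x^3$ over $\ff_4$ has Frobenius $-2$ and has $24$ automorphisms. Consider the model of $X$ over $\ff_4$ that classifies elliptic curves together with a symplectic isomorphism from their $N$-torsion to $E_0[N]$. Its $2\mu/24=\nu$ supersingular points are all rational. Hence $X$ has a purely inseparable endomorphism $\Phi$ of degree $4$ with at least $\nu$ fixed points.

Let $\Delta_j\subset X\times X$ be the graph of $\Phi^j$. For $i<j$, the graphs $\Delta_i$ and $\Delta_j$ meet with multiplicity $4^i$ over each fixed point. Define
\[\mathcal K_j=p_{1*}\big(p_2^*E(-\Delta_0-\dots-\Delta_{j-1})\big).\]
Then $\mathcal K_0$ is trivial of rank $h^0(E)$, and $\mathcal K_j=0$ for large $j$. Restriction to $\Delta_j$ embeds $\mathcal K_j/\mathcal K_{j+1}$ in a semistable bundle of rank $\rho$ and slope at most
\[t_j=4^j\sigma-\frac{4^j-1}{3}\nu.\]
So the ranks $\rho_j$ of these quotients satisfy $\rho_j\le\rho$, $\sum\rho_j\ge3\rho$ and $\sum\rho_jt_j\ge\deg\mathcal K_0=0$.

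Suppose that $\sigma<2\nu/7$. Then the $t_j$ are decreasing, and $t_0+t_1+t_2=21\sigma-6\nu<0$. In particular $t_2<0$. Therefore
\[\sum\rho_jt_j=\sum\rho_j(t_j-t_2)+t_2\sum\rho_j\le\rho(t_0+t_1+t_2)<0,\]
a contradiction.
\end{proof}

The second bound uses the spectral gap, as Abramovich \cite{Abr} did for pencils. The idea of testing the gap on a balanced map to projective space is from \cite{BLY}, and balanced maps to Grassmannians were studied in \cite{Wang}. We test it at large distances rather than infinitesimally.

\begin{prop}\label{spectral}
For every $w<25/64$ there is a constant $R$ such that every semistable bundle $E$ of slope at most $w\nu$ on any $X_\Gamma$ satisfies $h^0(E)\le R\rk E$.
\end{prop}
\begin{proof}
We may assume that $\Gamma=\Gamma(N)$ with $N\ge3$, and that $h^0(E)>0$. For a nonzero subspace $Z\subset H^0(E)$, let $E_Z$ be the subsheaf that it generates. Choose $Z$ with $\dim Z/\rk E_Z$ maximal, and of least dimension subject to this. Put $n=\dim Z$ and $\rho=\rk E_Z$. It suffices to bound $n/\rho$. We have $\deg E_Z\le w\nu\rho$, and
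\begin{equation}\label{stable}
\rk E_{Z'}>(\rho/n)\dim Z'\qquad\text{for }0\ne Z'\subsetneq Z.
\end{equation}

Trivialize $E_Z$ holomorphically on the upper half-plane. A basis of $Z$ gives a holomorphic $\rho\times n$ matrix $F_x$ of rank $\rho$. The orthogonal projector $P_x=F_x^*(F_xF_x^*)^{-1}F_x$ is a $\Gamma$-invariant function of $x$. Let $dx$ be the hyperbolic measure on $X_\Gamma$, scaled to have mass one.

\smallskip
\noindent\textbf{Step 1: the basis can be chosen so that $\int P_x\,dx=(\rho/n)I$.}
On positive Hermitian matrices $Q$ of determinant one, consider
\[\Psi(Q)=\int\log\frac{\det(F_xQF_x^*)}{\det(F_xF_x^*)}\,dx.\]
By the Cauchy--Binet formula, $\Psi$ is convex along geodesics. Let $S\ne0$ be Hermitian of trace zero, with distinct eigenvalues $s_1>\dots>s_l$, and let $Z_i$ be the sum of the first $i$ eigenspaces. The same formula and dominated convergence give
\[\lim_{t\to\infty}\frac{\Psi(\exp tS)}{t}=\sum_{i<l}(s_i-s_{i+1})\rk E_{Z_i}+s_l\rho.\]
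By \eqref{stable} this exceeds $(\rho/n)\tr S=0$. So $\Psi$ is proper and has a minimum. After a change of basis the minimum is at $Q=I$, and the vanishing of the derivative there is the claim.

\smallskip
\noindent\textbf{Step 2: a lower bound for correlations.}
Let $\mathbb E_t$ denote the average over $x\in X_\Gamma$ and over $x'$ on the hyperbolic circle of radius $t$ about $x$. Put $u(x)=\log\det(F_xF_x^*)$. The inequality of arithmetic and geometric means gives
\[\log\frac{\tr(P_xP_{x'})}{\rho}\ge\frac1\rho\Big(\log|\det(F_{x'}F_x^*)|^2-u(x)-u(x')\Big).\]
The first term in parentheses is subharmonic in $x'$, and equals $2u(x)$ at $x'=x$. By Green's formula, the average of $u(x')-u(x)$ over the circle is
\[\int_0^t\frac{1}{2\pi\sinh\tau}\Big(\int_{B(x,\tau)}\Delta u\Big)d\tau,\]
where $\Delta$ is the hyperbolic Laplacian. The function $\Delta u\ge0$ is $\Gamma$-invariant. Its integral over $X_\Gamma$, which has area $4\pi\nu$, is $4\pi\deg E_Z$. So its mean is at most $w\rho$. The ball $B(x,\tau)$ has area $2\pi(\cosh\tau-1)\le2\pi\sinh\tau$. We conclude that $\mathbb E_t\log(\tr(P_xP_{x'})/\rho)\ge-wt$, and Jensen's inequality gives
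\[\mathbb E_t\tr(P_xP_{x'})\ge\rho\exp(-wt).\]

\smallskip
\noindent\textbf{Step 3: an upper bound for correlations.}
By Kim--Sarnak \cite{KS}, the spectrum of $-\Delta$ on functions of mean zero lies in $[\frac{25}{64}(1-\frac{25}{64}),\infty)$. By the standard estimate for spherical functions, averaging over circles of radius $t$ has norm at most $c_0\exp(-25t/64)$ on such functions, with $c_0$ absolute. Apply this to the entries of $P_x-(\rho/n)I$. Since $\tr P_x^2=\rho$, we get
\[\mathbb E_t\tr(P_xP_{x'})\le\rho^2/n+c_0\rho\exp(-25t/64).\]
Thus $\rho/n\ge\exp(-wt)-c_0\exp(-25t/64)$, which is positive for some $t$ depending only on $w$.
\end{proof}

\subsection{Bounding the doubling constant}

\begin{proof}[Proof of Theorem \ref{doubling}]
The hypothesis is $e\le2\nu/9$. Lemma \ref{convex} with $m=1$ and $j=2$ gives an isogeny bundle of slope $e+2\delta$ to which Proposition \ref{char2} applies. So $e+2\delta\ge2\nu/7$, and therefore
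\[2(e-\delta)\le3e-\frac{2\nu}{7}\le\frac{8\nu}{21}.\]
Next take $m=a$ and $j=4$. As $(1-1/a)^a\le1/2$, we obtain $e+4\delta/a\ge2\nu/7$ in the same way. Since $\delta\le2e$, this gives $a\le28$.

Finally, take $m=2000$ in Lemma \ref{koszul}. The bundle $E_2(M)$ has rank $n$ and slope
\[2(e-\delta)+\frac{(a+1)\delta}{m}\le\Big(\frac8{21}+\frac{29\cdot4}{9\cdot2000}\Big)\nu<0.39\,\nu.\]
Since $0.39<25/64$, Proposition \ref{spectral} gives $h^0(E_2(M))\le Rn$ with $R$ absolute. Hence $r\le R\binom{3999}{28}$.
\end{proof}

\section{Maps from \texorpdfstring{$X(p)$}{X(p)} to Abelian Varieties}

The modular degree of an elliptic curve over $\qq$ grows faster than its conductor. This follows by comparing its height with the Petersson norm of its newform, an idea going back to Frey; see \cite{Wat}. We need a version for abelian varieties of bounded dimension, with no assumption on the field of definition.

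\begin{thm}\label{nomaps}
For every $c$, the following holds for all sufficiently large primes $p$. Let $z\colon X(p)\to B$ be a generating morphism over $\cc$ with $1\le\dim B\le c$. Suppose that $\deg z^*\Theta\le c\mu$ for some ample line bundle $\Theta$. Then $p\equiv3\pmod4$, and $B$ contains an elliptic curve with complex multiplication by $\qq(\sqrt{-p})$.
\end{thm}

Throughout this section, we suppose that $z$ satisfies the hypotheses but not the conclusion, and we bound $p$. Implied constants depend only on $c$, and on $\epsilon$ where indicated. Let $J$ be the Jacobian of $X=X(p)$. Replacing $B$ by an isogenous variety and $\Theta$ by its pullback, we may assume that $J\to B$ has connected kernel. We may also assume that $B$, $z$ and $\Theta$ are defined over $\bar\qq$. Put $b=\dim B$ and $h=\max(h_F(B),2)$, where $h_F$ is the stable Faltings height.

\subsection{Newforms}\label{newforms}

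Rescaling the upper half-plane by $p$ identifies $X$ with the curve of $\Gamma_0(p^2)\cap\Gamma_1(p)$. We write differentials as $\omega=\sum a_n(\omega)q^n\,dq/q$, and set $\|\omega\|^2=\mu^{-1}\int_Xi\,\omega\wedge\bar\omega$. The group $G=\mathrm{SL}_2(\ff_p)$ acts on $X$. It contains the diamond operators $\langle u\rangle$, and its upper unipotent subgroup acts by $q\mapsto\zeta q$ with $\zeta^p=1$.

Let $\chi$ be the quadratic character modulo $p$, and let $k_0$ be the corresponding quadratic field. Let $\mathcal N$ be the set of weight $2$ newforms of trivial character and level dividing $p^2$. For $f\in\mathcal N$, let $f^\chi\in\mathcal N$ be its twist, $A_f$ its abelian variety, and $\rho_f$ its Galois representation over $\bar\qq_2$. Every even character modulo $p$ is a square, so every newform on $X$ is a twist of some $f\in\mathcal N$ by a character $\xi$ modulo $p$.

We use the following facts from \cite{Rib77,Rib80,Shi}. If $f$ has complex multiplication, then $p\equiv3\pmod4$, and $A_f$ is geometrically isogenous to a power of an elliptic curve with complex multiplication by $\qq(\sqrt{-p})$. Otherwise $f\ne f^\chi$, and $\rho_f$ is irreducible on every open subgroup. Suppose that two such representations $\rho_f$ and $\rho_{f'}$ are isomorphic on an open subgroup. By Schur's lemma they differ by a character. This character has order at most $2$ and is unramified outside $p$, so $f'\in\{f,f^\chi\}$.

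\begin{lem}\label{descent}
The variety $B$ has a model over $k_0$. There is a set $\Sigma\subset\mathcal N$ of forms without complex multiplication, stable under Galois conjugation and under $f\mapsto f^\chi$, such that the simple factors of $\Res_{k_0/\qq}B$ are, up to isogeny, the $A_f$ with $f\in\Sigma$.
\end{lem}
\begin{proof}
The Tate module of $J$ over $\bar\qq_2$ is a sum of representations $\rho_f\otimes\xi$. On such a summand $\langle u\rangle$ acts by $\xi(u)^{\pm2}$, with a sign that depends only on conventions. An element of $G_{k_0}$ acts on $\zeta_p$ by an exponent $u^2$, with $u$ well defined up to sign. Twist $J_{k_0}$ by the homomorphism sending this element to $\langle u\rangle^{\mp1}$. The result is a model $J'$ whose Tate module is a sum of representations $\rho_f|_{G_{k_0}}$.

The Tate module of $\hat B\subset J'$ is stable under an open subgroup, and by assumption it involves no form with complex multiplication. By the facts above, it is stable under $G_{k_0}$. So $\hat B$ and $B$ are defined over $k_0$. The last assertion follows by inducing to $G_\qq$ and applying Faltings' isogeny theorem \cite{Fal83}.
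\end{proof}

Choose representatives $\Sigma_0\subset\Sigma$ modulo twisting by $\chi$. Let $\omega$ be the pullback of a holomorphic differential under any morphism from $X$ to a Galois conjugate of $B$. The factors of $J$ that do not belong to twists of forms in $\Sigma$ have no nonzero map to such a conjugate. Hence $\omega$ is a sum of Hecke eigenforms with eigenvalues $\xi(\ell)a_\ell(f)$ at primes $\ell\ne p$, where $f\in\Sigma_0$. These systems of eigenvalues are distinct. So there are unique functions $c_f\colon\ff_p^\times\to\cc$, depending linearly on $\omega$, such that
\begin{equation}\label{kirillov}
a_n(\omega)=\sum_{f\in\Sigma_0}c_f(n)a_n(f)\qquad\text{for }p\nmid n.
\end{equation}

The forms $f_\xi=\sum_{p\nmid n}\xi(n)a_n(f)q^n$ are differentials on $X$. They are orthogonal to each other and to every form whose expansion involves only powers of $q^p$. By Rankin--Selberg, $\|f_\xi\|^2$ is comparable to $L(1,\Sym^2f)$, which is $\gg_\epsilon p^{-\epsilon}$ by Hoffstein--Lockhart \cite{HL}. Parseval's identity on $\ff_p^\times$ therefore gives
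\begin{equation}\label{parseval}
\sum_{f\in\Sigma_0}\sum_{v\in\ff_p^\times}|c_f(v)|^2\ll_\epsilon p^{1+\epsilon}\|\omega\|^2.
\end{equation}
Since $\langle u\rangle f_\xi=\xi(u)^2f_\xi$, applying $\langle u\rangle$ to $\omega$ replaces $c_f(v)$ by $c_f(u^2v)$.

\subsection{A lower bound for the height}

\begin{lem}\label{lower}
We have $\log p\ll h$.
\end{lem}
\begin{proof}
By Zarhin's trick, $Z=(B\times\hat B)^4$ has a principal polarization over $k_0$, and $h_F(Z)=8h_F(B)$. A level $3$ structure on $Z$ gives a point $P$ of bounded degree on the fine moduli scheme $\mathcal A_{8b,3}$. Fix an immersion of this scheme in a projective space over $\zz[1/3]$. The Weil height of $P$ is $O(h)$, by Faltings' comparison of heights \cite{Fal83,Paz}.

Put $K_1=\qq(P)$. By Silverman's inequality \cite{Silm}, the logarithm of the absolute discriminant of $K_1$ is $O(h)$. The boundary of $\mathcal A_{8b,3}$ is cut out by finitely many fixed forms, one of which is nonzero at $P$. By the product formula, if $P$ reduces to the boundary at a prime above $p$, then $\log p\ll h$. We may therefore assume that $K_1$ is unramified at $p$ and that $P$ is integral at all primes above $p$.

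The universal family then gives an abelian variety $Z_1/K_1$, geometrically isomorphic to $Z$, with good reduction above $p$. Its $3$-torsion is rational, so all its endomorphisms are defined over $K_1$ \cite{Silb}. By \cite{Fal83}, the irreducible constituents of its Tate module stay irreducible on open subgroups. Let $f\in\Sigma$. One of these constituents agrees with $\rho_f$ on an open subgroup, and so differs from $\rho_f|_{G_{K_1}}$ by a character. Hence inertia at $p$ acts on $\rho_f$ through a scalar character. Taking determinants, this character is trivial or $\chi$. By \cite{Car}, one of $f$ and $f^\chi$ has level $1$, which is impossible in weight $2$.
\end{proof}

\subsection{Congruences between newforms}

We use the isogeny and endomorphism estimates of Masser--W\"ustholz \cite{MW93,MW94}, in the polarization-free form of Gaudron--R\'emond \cite{GR14,GR23}. For an abelian variety over $\qq$ of bounded dimension and height $O(h)$, they state that:
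\begin{enumerate}
\item it has isogenies of degree $h^{O(1)}$ to and from every variety isogenous to it over $\qq$, and
\item the discriminant of its endomorphism ring is $h^{O(1)}$.
\end{enumerate}

\begin{lem}\label{congruence}
There is a positive integer $M\le h^{O(1)}$ with the following property. Let $(x_f)_{f\in\Sigma}$ be algebraic numbers such that $\sum_fx_fa_\ell(f)$ is an algebraic integer for every prime $\ell\ne p$. Then every $Mx_f$ is an algebraic integer.
\end{lem}
\begin{proof}
Let $B_0$ be the product of one variety isogenous to $A_f$ for each Galois orbit in $\Sigma$, chosen so that $\O=\operatorname{End}B_0$ is the product of the rings of integers of the coefficient fields. The variety $\Res_{k_0/\qq}B$ has height $2h_F(B)$ and is isogenous to a product of positive powers of the factors of $B_0$. Faltings heights are bounded below in bounded dimension, so (1) gives $h_F(B_0)\ll h$. By (2), $\operatorname{disc}\O\le h^{O(1)}$.

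The adelic Tate module of $B_0$ is free of rank $2$ over $\hat\O$. Identify that of $B_0^2$ with $\mathcal M=M_2(\hat\O)$, so that Galois acts by left multiplication and endomorphisms act by right multiplication. Let $\mathcal R\subset\mathcal M$ be the additive span of the image of Galois. For $n\ge1$, the lattice $\mathcal R+n\mathcal M$ is the Tate module of a variety isogenous to $B_0^2$ over $\qq$. By (1), it contains a left ideal $\mathcal Mu$ with index $m\le h^{O(1)}$. Since $1\in\mathcal R$, this ideal contains $m$, and so
\[m\mathcal M\subset\mathcal R+n\mathcal M.\]

Let $\mathfrak T\subset\O$ be the additive span of the Hecke eigenvalues $a_\ell$ for $\ell\ne p$. Taking traces and using Chebotarev's theorem, we get $m\O\subset\mathfrak T+n\O$. As $n$ runs through the factorials, some value of $m$ occurs infinitely often. For that value, $m\O\subset\mathfrak T$.

The forms $f\in\Sigma$ correspond to the ring homomorphisms $\iota_f\colon\O\to\bar\qq$. By hypothesis, $\sum x_f\iota_f$ takes integral values on $m\O$. By Cramer's rule we may take $M=m\,|\!\operatorname{disc}\O|$.
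\end{proof}

\subsection{An upper bound for the height}

Inequality \eqref{parseval} controls the $c_f(v)$ only on average, so we need many of them to be nonzero.

\begin{lem}\label{support}
Let $p\ge5$, and let $\omega\ne0$ be a holomorphic differential on $X$. For some $g\in G$, the integers $n$ with $a_n(g^*\omega)\ne0$ meet at least $(p+1)/5$ residue classes modulo $p$.
\end{lem}
\begin{proof}
Assume that $\|\omega\|=1$. For each of the $p+1$ subgroups $N\subset G$ of order $p$, let $\Pi_N$ be the projection onto $N$-invariants, and let $\omega=\sum_\eta\omega_{N,\eta}$ be the decomposition under the characters of $N$. Then
\[\|\Pi_N(\omega\otimes\bar\omega)\|^2=\sum_\eta\|\omega_{N,\eta}\|^4.\]
The operator $\sum_N\Pi_N$ acts on an irreducible representation $\varrho$ by the scalar $(p+1)\dim\varrho^N/\dim\varrho$. By the character table of $G$, this is at most $2$ for nontrivial $\varrho$.

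Nontrivial representations of $G$ have dimension at least $(p-1)/2$, and $X$ has no nonzero $G$-invariant holomorphic differential. The $G$-invariant part of $\omega\otimes\bar\omega$ is thus a nonnegative operator of trace $1$ whose nonzero eigenvalues have multiplicity at least $(p-1)/2$. Its squared norm is at most $2/(p-1)$. Hence
\[\sum_N\sum_\eta\|\omega_{N,\eta}\|^4\le2+\frac{2(p+1)}{p-1}\le5.\]
For some $N$ the inner sum is at most $5/(p+1)$. By Cauchy--Schwarz, at least $(p+1)/5$ of the components $\omega_{N,\eta}$ are nonzero. Now conjugate $N$ to the upper unipotent subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nomaps}]
Let $K$ be a number field over which $B$ is semistable, over which $z$, $\Theta$ and the action of $G$ are defined, and which contains the coefficients of all the $f_\xi$. Let $\Omega$ be the $\O_K$-module of invariant differentials on the N\'eron model of $B$.

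\smallskip
\noindent\textbf{Integral functionals.}
For $\omega\in\Omega$ and $g\in G$, the differential $(zg)^*\omega$ has integral Fourier coefficients. Indeed, $X$ is covered by $X_1(p^2)$, which has a model that is smooth over $\zz$ along the cusp $\infty$, with formal parameter $q$ \cite{DI}. Its base change to $\O_K$ is still smooth there, so the N\'eron mapping property applies.

Let $c_f$ be the functions attached to $(zg)^*\omega$ by \eqref{kirillov}, and fix $v\in\ff_p^\times$. Applying the integrality statement to all diamond translates, we see that $\sum_{f\in\Sigma_0}c_f(v)a_\ell(f)$ is integral whenever $\chi(\ell)=\chi(v)$. Hence
\[\sum_{f\in\Sigma_0}c_f(v)\,\frac{a_\ell(f)+\chi(v)a_\ell(f^\chi)}{2}\]
is integral for every prime $\ell\ne p$. By Lemma \ref{congruence}, the functional
\[\lambda_{g,f,v}\colon\omega\mapsto Mc_f(v)\]
maps $\Omega$ to $\O_K$.

\smallskip
\noindent\textbf{Choosing small functionals.}
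For each embedding $\sigma\colon K\to\cc$, give $\Omega\otimes_\sigma\cc$ the norm $\|(z^\sigma)^*\omega\|$, and write $\|\cdot\|_\sigma$ for the dual norm. The curve $X$ and the parameter $q$ are defined over $\qq$. So \eqref{parseval}, applied to the conjugate representatives $\Sigma_0^\sigma$ and summed over an orthonormal basis, shows that for all $g$ and $\sigma$,
\begin{equation}\label{dual}
\sum_{f,v}\|\lambda_{g,f,v}\|_\sigma^2\ll_\epsilon M^2p^{1+\epsilon}.
\end{equation}

We choose linearly independent functionals $\lambda_1,\dots,\lambda_b$ inductively. Given $j<b$ of them, take $\omega\ne0$ in their common kernel. By Lemma \ref{support} and \eqref{kirillov}, there is a $g$ such that $\lambda_{g,f,v}(\omega)\ne0$ for at least $(p-4)/5$ pairs $(f,v)$. By \eqref{dual}, one of these functionals satisfies
\[\frac1{[K:\qq]}\sum_\sigma\|\lambda_{g,f,v}\|_\sigma^2\ll_\epsilon M^2p^\epsilon.\]
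We take it to be $\lambda_{j+1}$.

\smallskip
\noindent\textbf{Comparison with the Faltings norm.}
Fix $\sigma$, and write the invariant Chern form of $\Theta^\sigma$ as $\frac i2\sum_{j=1}^b\omega_j\wedge\bar\omega_j$. Then
\[\sum_j\|(z^\sigma)^*\omega_j\|^2=\frac{2\deg z^*\Theta}{\mu}\le2c.\]
On the other hand, the squared Faltings norm of $\omega_1\wedge\dots\wedge\omega_b$ is $h^0(\Theta)\ge1$, up to a constant depending only on $b$. So our norm on $\det\Omega$ is at most a constant times the Faltings norm. Dually, the Faltings norm of $\lambda_1\wedge\dots\wedge\lambda_b$ at $\sigma$ is $O(\prod_j\|\lambda_j\|_\sigma)$.

This wedge product is a nonzero element of the dual of $\det\Omega$, a Hermitian line bundle of normalized degree $-h_F(B)$. By concavity of the logarithm,
\[h_F(B)\le\frac1{[K:\qq]}\sum_{\sigma,j}\log\|\lambda_j\|_\sigma+O(1)\le b\log M+b\epsilon\log p+O_\epsilon(1).\]
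We have $\log M\ll\log h$ by Lemma \ref{congruence}, and $\log p\ll h$ by Lemma \ref{lower}. Taking $\epsilon$ small in terms of $c$, we conclude that $h$ is bounded. Hence so is $p$.
\end{proof}

\section{Number-Theoretic Consequences}

The description of $X(p)$ in Section \ref{newforms} gives a cyclic cover $X_1(p^2)\to X(p)$ of degree $p$, defined over $\qq$. Its group is generated by $\langle1+p\rangle$.

\begin{lem}\label{psquared}
A generating morphism $z\colon X_1(p^2)\to B$ with $\dim B<(p-1)/2$ factors through $X(p)$.
\end{lem}
\begin{proof}
Let $f$ be a newform of level $p^2$ whose character $\psi$ has conductor $p^2$. The order of $\psi$ is divisible by $p$, and inertia at $p$ acts on $\rho_f$ by $1\oplus\psi$. This is not invariant under twisting by $\chi$, so $f$ has no complex multiplication. Thus $A_f$ is geometrically isotypic, and the representations of the conjugates of $f$ are irreducible on open subgroups \cite{Rib77,Rib80}.

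If $\rho_f$ and $\rho_{f^\sigma}$ agree on an open subgroup, then they are twists of each other, so $\psi^\sigma=\psi^{\pm1}$. The Tate module of a geometrically simple factor of $A_f$ therefore has at least $(p-1)/2$ distinct two-dimensional constituents. So $A_f$ has no nonzero map to $B$.

It follows that the differentials pulled back from $B$ are invariant under $\langle1+p\rangle$. Thus $z\circ\langle1+p\rangle-z$ is constant. The constant is zero because $\langle1+p\rangle$ fixes the cusp $1/p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
Suppose that $C_\cc$ has an abelian family of degree at most $\mu/54$. Theorem \ref{doubling} and Corollary \ref{albanese} give a generating morphism $z\colon C\to B$ with $1\le\dim B\le c$ and $\deg z^*\Theta\le c\mu$, where $c$ is absolute. By composing with $X(p)\to C$, or by Lemma \ref{psquared}, we obtain such a morphism from $X(p)$. The ratio of the degree to the index does not change.

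For large $p$, Theorem \ref{nomaps} shows that $p\equiv3\pmod4$ and that $B$ contains an elliptic curve $E$ with complex multiplication by $\qq(\sqrt{-p})$. This is impossible for $X_0(p)$ and $X_1(p)$, since no weight $2$ newform of prime level has complex multiplication. This proves the last assertion of the theorem.

In the remaining cases, suppose that the family is defined over a number field $K\subset k\cdot\qq^{\mathrm{ab}}$. Then so is $B$. All endomorphisms of $B$ are defined over $K'=K(B[3])$ \cite{Silb}, and hence so is $E$. Therefore $K'(\sqrt{-p})$ contains the Hilbert class field of $\qq(\sqrt{-p})$. By genus theory, this class field meets $\qq^{\mathrm{ab}}$ only in $\qq(\sqrt{-p})$. So the class number is at most $3^{4c^2}[k:\qq]$, which bounds $p$ in terms of $k$.

Thus, for the fields $K$ in the statement, $C$ has no abelian family of degree at most $\mu/54$ defined over $K$. Let $x$ be a closed point of $C_K$ of degree $e\le\mu/54$. If $h^0(\O(x))\ge2$, then $|x|$ is basepoint-free because $x$ is irreducible, so $x$ is $\pp^1$-parameterized. The points with $h^0(\O(x))=1$ inject into $W_eC(K)$. Suppose that there are infinitely many of them. By Faltings' theorem \cite{Fal94}, the Zariski closure of their classes contains a translate $\O(x)\otimes A$, where $x$ is one of these points and $A$ is a nonzero abelian subvariety defined over $K$. Removing the fixed part gives an abelian family over $K$, a contradiction.
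\end{proof}

The degree in the next lemma agrees with the upper bounds for $X_1(p^2)$ found by Derickx and van Hoeij \cite{DvH}. We include the computation for completeness.

\begin{lem}\label{unit}
For $p\ge5$, the curves $X(p)$ and $X_1(p^2)$ have $\qq$-gonality less than $\mu/54$.
\end{lem}
\begin{proof}
It suffices to treat $X(p)$, for which $\mu/54=p(p^2-1)/108$. Let $B_2$ be the periodic second Bernoulli function, and consider the generalized eta functions
\[E_j(\tau)=q^{pB_2(j/p)/2}\prod_{n>0,\ n\equiv\pm j\ (p)}(1-q^n),\qquad q=\exp(2\pi i\tau).\]
By the transformation law and the formula for cusp orders in \cite[Corollary 2 and Lemma 2]{Yang}, the quotient $E_2/E_1$ is a modular unit for $\Gamma(p)$. It has a rational expansion at $\infty$. Its divisor is supported on the cusps $v/p$ with $1\le v<p/2$, where it has order
\[\frac{p^2}{2}\Big(B_2(2v/p)-B_2(v/p)\Big)=\frac{v(3v-p)}{2}.\]
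Its degree is therefore $\sum_{1\le v<p/3}v(p-3v)/2$. This equals $(p-1)^2(p+2)/108$ if $p\equiv1\pmod3$, and $(p+1)^2(p-2)/108$ if $p\equiv2\pmod3$. Both are less than $p(p^2-1)/108$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{unit}, $\gon_K(C)<\mu/54$. No point of degree less than $\gon_K(C)$ is $\pp^1$-parameterized, so by Theorem \ref{points} there are only finitely many such points. Hence $\airr_K(C)\ge\gon_K(C)$, and \eqref{frey} gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{x0x1}]
Theorem \ref{points} gives $\airr_K(C)\ge\min(\gon_K(C),\mu/54)$. The curve $X_0(p)$ has at least $(p+1)/12$ points over $\ff_4$, so its $\qq$-gonality is at least $(p+1)/60$ \cite{Ogg}. The complex gonality of $X_1(p)$ is at least $\frac{975}{4096}\cdot\frac{\mu}{24}>\mu/101$ by \cite{Abr,KS}, and here $\mu=(p^2-1)/2$.
\end{proof}

\end{document}
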